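\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\fl}[1]{\lfloor{#1}\rfloor}
\newcommand{\ce}[1]{\lceil{#1}\rceil}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\e{\varepsilon}\def\one{\mathbf 1}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cJ{\mathcal J}

\begin{document}
\title[Driven elastic line]{Positivity of the velocity exponent for the driven elastic line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Barrier, critical exponent, depinning, last-passage percolation,
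quenched Edwards--Wilkinson equation, renormalization, tilt symmetry.}
\subjclass[2020]{60K35, 60K37, 82C27}

\begin{abstract}
We consider the quenched Edwards--Wilkinson equation on the integer line in a
bounded, positively associated random medium with finite range of dependence.
The force $F_c$ at which the speed of the interface becomes positive is
identified as a last-passage constant. We prove that above $F_c$ the speed is at
most $C(F-F_c)^\beta$ for some $\beta>0$, and that at $F_c$ the height grows no
faster than $t^{1-\beta/2}$. The disorder can have any strength.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns an elastic line that is pulled through a random medium, known
as the one-dimensional {\sl quenched Edwards--Wilkinson model}. At time $t$ the
line has height $u(x,t)$ above the site $x\in\Z$. It evolves by
\be\label{qew}
\partial_tu(x,t)=\bigl[\Delta u(x,t)+F-f_x(u(x,t))\bigr]^+,\qquad u(x,0)=0.
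\ee
Here $\Delta w(x)=w(x+1)+w(x-1)-2w(x)$ is the elastic force, $F\ge0$ is the
driving force, and $f_x(y)$ is the random resistance of the medium at the point
$(x,y)$. The positive part forbids backward motion. Remark \ref{rm:plus} covers
the equation without it.

A weak force leaves the line stuck, and a strong force moves it at a positive
speed $v(F)$. The change occurs at a critical force $F_c$ and is called the
{\sl depinning transition}. Since the work of Fisher \cite{Fis}, Nattermann et
al.\ \cite{NSTL} and Narayan and Fisher \cite{NF}, it has been regarded as a
critical phenomenon, with
\[ v(F)\approx(F-F_c)^\beta\qquad\text{as }F\searrow F_c. \]
Simulations of the line give $\beta\approx0.33$ \cite{DK} and, in larger systems,
$\beta\approx0.25$ \cite{FBK}. The most basic part of this prediction is that the
{\sl velocity exponent} $\beta$ is positive, so that the speed tends to zero at
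least as fast as a power of $F-F_c$. We prove this, together with an algebraic
decay of the speed at $F_c$ itself.

Earlier rigorous work runs as follows. In periodic media the transition was
analyzed by Dirr and Yip \cite{DY}. In random media, Dirr, Dondl and Scheutzow
\cite{DDS} proved pinning at small forces. Coville, Dirr and Luckhaus \cite{CDL}
ruled out pinning at large forces, and Dondl and Scheutzow \cite{DS12,DS17} proved
that the speed is then positive, even among unbounded obstacles. These results do
not reach the critical force. Bodineau and Teixeira \cite{BT} gave a finite-size
criterion for positive speed and verified it up to the threshold for a class of
Lipschitz interfaces. They left dynamics with unbounded gradients, such as
\eqref{qew}, as an open problem. Their criterion bounds the speed from below. We
have found no algebraic upper bound near $F_c$ for \eqref{qew} in the literature.

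Unbounded gradients are a real feature of the problem. The critical line is
expected to deviate from a straight segment of length $n$ by about $n^{5/4}$
\cite{FBK}, so it cannot be approximated by a Lipschitz interface.

Our proof rests on {\sl traps}. A trap is a time-independent supersolution on an
interval, low in the middle and high at both ends. It holds back the middle of the
line until the line has climbed past one of the ends. We show that at force $F_c$
traps occur with probability bounded below on a positive proportion of all
geometric length scales. Each such scale removes a fixed fraction of the speed.
An excess force $\delta$ preserves the traps on about $\log(1/\delta)$ scales, and
this gives the bound $\delta^\beta$.

The scheme is analogous to Kesten's power law estimates in planar percolation
\cite{Kes81}, with traps in the role of dual circuits. The main task is to find a
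substitute for the Russo--Seymour--Welsh theorem. Several ingredients are
borrowed. The no-passing rule is due to Middleton \cite{Mid}, and the tilt symmetry
\eqref{tilt} is standard in physics \cite{NF}. The martingale and doubling
arguments of Section \ref{sec:Fc} follow Kesten \cite{Kes93} and Alexander
\cite{Ale}. The path counting there is in the spirit of \cite{CDL,DS12}.
Supersolutions were built as minima of local pieces in \cite{DDS}. We select
scales by the argument of Pliss \cite{Pli}, and by a use of record scales similar
to that of Basu, Sidoravicius and Sly \cite{BSS}.

\smallskip
{\bf Organization of the paper.}
Section \ref{sec:results} gives the assumptions and the results.
Section \ref{sec:Fc} studies the last-passage problem that defines $F_c$.
Section \ref{sec:bar} introduces barriers and selects the scales.
Section \ref{sec:trap} constructs the traps.
Section \ref{sec:speed} turns traps into bounds on the speed.
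Appendix \ref{app} proves the comparison principle and a renewal property.

\smallskip
{\bf Notation and conventions.}
When $[a,b]$ is the domain of a function on $\Z$, it denotes the integers from $a$
to $b$. Its length is $b-a$, and its interior consists of the integers $a<x<b$.
The {\sl chord} of $w$ over $[a,b]$ is the affine function that agrees with $w$ at
$a$ and $b$. Constants $c,C\in(0,\infty)$ depend only on the law of the medium and
can change between occurrences.

\section{Main results}\label{sec:results}

\subsection{Assumptions}
Fix $K,L\in(0,\infty)$. A {\sl medium} is a family $f=(f_x)_{x\in\Z}$ of
$L$-Lipschitz functions $f_x:\R\to[0,K]$, called columns. The space of media is
compact under pointwise convergence. An event is {\sl increasing} if together with
$f$ it contains every medium $f'\ge f$. The law $\P$ of the medium satisfies the
following conditions throughout.
\begin{enumerate}[\ \ \rm({A}1)]
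\item The columns are i.i.d., and $f_0(y+\cdot)$ has the law of $f_0$ for each
$y\in\R$.
\item For each $y\in\R$, the restrictions of $f_0$ to $(-\infty,y]$ and to
$[y+1,\infty)$ are independent.
\item $\P(E\cap E')\ge\P(E)\P(E')$ for all increasing events $E$ and $E'$.
\end{enumerate}
The basic example is the Poisson obstacle model
$f_x(y)=\max_ia_{x,i}\,\phi(y-y_{x,i})$. Here $\phi\ge0$ is Lipschitz and supported
in $[-\frac12,\frac12]$, the points $(y_{x,i})_i$ form independent homogeneous
Poisson processes, and the strengths $a_{x,i}\ge0$ are bounded and i.i.d.
Condition (A3) is then the Harris inequality for Poisson processes
\cite[Theorem 20.4]{LP}.

For $\varphi:\Z\to\R$ put $f^\varphi_x(y)=f_x(\varphi(x)+y)$. Condition (A1) gives
the {\sl tilt symmetry}
\be\label{tilt}
f^\varphi\text{ has law $\P$ for every deterministic $\varphi$.}
\ee

The right side of \eqref{qew} is Lipschitz on $\ell^\infty(\Z)$, so there is a
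unique solution. It is nondecreasing in $t$, and its law is invariant under shifts
of $x$. By Lemma \ref{lm:comp} it is nondecreasing in $F$ and satisfies
$0\le u(x,t)\le Ft$.

\subsection{The critical force}
Define
\be\label{Gn}
G_n=\max_w\sum_{x=1}^n\Delta w(x),
\ee
where the maximum is over $w:[0,n+1]\to\R$ with $w(0)=w(1)=0$ and
$\Delta w(x)\le f_x(w(x))$ for $1\le x\le n$. This is a last-passage problem in
which a path collects slope from the medium.

\begin{theorem}\label{th:Fc}
The limit $F_c=\lim_{n\to\infty}n^{-1}\E G_n\in[0,K]$ exists, and
\be\label{rate}
F_cn-C\sqrt{n\log n}\le\E G_n\le F_cn\qquad\text{for }n\ge2.
\ee
If $F=F_c+\delta$ with $0<\delta\le1$, then $\E u(0,t)\ge c\,\delta^4t$ for all
$t\ge0$.
\end{theorem}

The proof is in Section \ref{sec:Fc}. The role of the last assertion is to show
that $F_c$ is the true threshold for positive speed.

\subsection{The speed at and above the critical force}
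Our main result is the following bound, proved in Section \ref{sec:speed}.

\begin{theorem}\label{th:main}
There exist $\beta\in(0,1)$ and $C<\infty$ with this property. If $F=F_c+\delta$
with $0\le\delta\le1$, then for all $t\ge1$ and $y\ge0$,
\[
\P\bigl\{u(0,t)>C\bigl(\delta^\beta t+t^{1-\beta/2}\bigr)+y\sqrt t\,\bigr\}
\le Ce^{-y}.
\]
\end{theorem}

Integrate over $y$, or apply the Borel--Cantelli lemma at integer times with
$y=2\log t$. Together with Theorem \ref{th:Fc} this gives the following
description of the transition.

\begin{corollary}\label{cor}
\begin{enumerate}[\ \ \rm(i)]
\item If $F\le F_c$, then $\E u(0,t)\le Ct^{1-\beta/2}$ for $t\ge1$. Almost
surely, $u(x,t)=O(t^{1-\beta/2})$ as $t\to\infty$ for every $x$.
\item If $F_c<F\le F_c+1$, then
\[
c(F-F_c)^4\le\varliminf_{t\to\infty}\frac{\E u(0,t)}t
\le\varlimsup_{t\to\infty}\frac{\E u(0,t)}t\le C(F-F_c)^\beta.
\]
The upper bound also holds almost surely for $\varlimsup_{t\to\infty}u(x,t)/t$.
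\end{enumerate}
\end{corollary}

Our $\beta$ is small and depends on $\P$. We do not prove that the speed obeys an
exact power law.

\begin{remark}\label{rm:plus}
The bounded solution of $\partial_t\tilde u=\Delta\tilde u+F-f_x(\tilde u)$ with
$\tilde u(\cdot,0)=0$ is a subsolution of \eqref{qew}. Hence all the upper bounds
apply to it. It is common to remove the obstacles from the initial position of the
line, for instance by replacing $f_x(y)$ with $(y^+\wedge1)f_x(y)$. Then $\tilde u$
is nondecreasing in $t$ and lies between the solutions of \eqref{qew} started at
heights $0$ and $1$. In that case the lower bound applies as well.
\end{remark}

\section{The last-passage problem}\label{sec:Fc}

This section proves Theorem \ref{th:Fc}. Given reals $e(1),\dots,e(n)$, an
{\sl $e$-path} is a function $w:[0,n+1]\to\R$ such that
\[ \Delta w(x)\le f_x(w(x))+e(x)\qquad\text{for }1\le x\le n. \]
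Its {\sl gain} is $\sum_{x=1}^n\Delta w(x)$, the final slope minus the initial
slope. Let $G_n^e(a,b)$ be the largest gain of an $e$-path with $w(0)=a$ and
$w(1)=b$.

The function $\varphi$ with these initial values and $\Delta\varphi=e$ is an
$e$-path. Any path with at least the gain of $\varphi$ satisfies
$|\Delta w-e|\le Kn$. So the maximum is attained, and a maximizer is within $Cn^3$
of $\varphi$. Subtracting $\varphi$ and using \eqref{tilt} gives
\be\label{Glaw}
G_n^e(a,b)\overset{d}=G_n+\sum_{x=1}^ne(x),\qquad\text{where }0\le G_n\le Kn.
\ee

\begin{lemma}\label{lm:conc}
$\P\{|G_n-\E G_n|\ge y\}\le2\exp(-2y^2/(K^2n))$ for $y\ge0$.
\end{lemma}

\begin{proof}
Let $\cF_x=\sigma(f_1,\dots,f_x)$ and fix $x\in[1,n]$. Let $G^-$ and $G^+$ be the
values of $G_n$ when the column $f_x$ is replaced by the constant $0$ and by the
constant $K$, respectively. Then $G^-\le G_n\le G^+$, so $\E[G_n\mid\cF_x]$ lies
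between $\E[G^-\mid\cF_{x-1}]$ and $\E[G^+\mid\cF_{x-1}]$.

Put $\varphi(z)=K(z-x)^+$. The map $w\mapsto w+\varphi$ shows that
$G^+(f)=G^-(f^\varphi)+K$. Since $\varphi$ vanishes on $[0,x]$, the media $f$ and
$f^\varphi$ have the same conditional law given $\cF_{x-1}$. Thus the two bounds
differ by exactly $K$. Apply the Azuma--Hoeffding inequality to the martingale
$\E[G_n\mid\cF_x]$.
\end{proof}

The next lemma makes the upper bound uniform over the starting point.

\begin{lemma}\label{lm:unif}
Let $R\ge1$, $|e(1)|\le R$ and $y\ge0$. Outside an event of probability at most
$CR^2\exp(-2y^2/(K^2n))$, every $e$-path with $|w|\le R$ on $\{0,1,2\}$ has gain
at most
\[ \E G_n+\sum_{x=1}^ne(x)+K+2+y. \]
\end{lemma}

\begin{proof}
Change $w$ at two sites by setting $\tilde w(1)=\fl{w(1)}$ and
$\tilde w(0)=\fl{2\tilde w(1)-w(2)+e(1)}$. Then
$\Delta\tilde w(1)\in(e(1)-1,e(1)]$. If $n\ge2$, then also
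$\Delta\tilde w(2)\in(\Delta w(2)-1,\Delta w(2)]$. So $\tilde w$ is an $e$-path,
and its gain falls short of that of $w$ by at most $K+2$. There are at most $CR^2$
possible pairs $(\tilde w(0),\tilde w(1))$. Apply \eqref{Glaw} and Lemma
\ref{lm:conc} to each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Fc}]
Condition on the first $n$ columns and continue an optimal path optimally through
the next $m$. By \eqref{Glaw}, $\E G_{n+m}\ge\E G_n+\E G_m$. Hence $F_c$ exists and
$\E G_n\le F_cn$.

The first half of an optimal path for $G_{2n}$ gains at most $G_n$. Apply Lemma
\ref{lm:unif} to the second half, with $R=Cn^3$ and $y$ a large multiple of
$\sqrt{n\log n}$. On the exceptional event use the bound $Kn$. The result is
$\E G_{2n}\le2\E G_n+C\sqrt{n\log n}$. Summing along $n,2n,4n,\dots$ gives
\eqref{rate}.

Now let $F=F_c+\delta$ and fix $t$. Put $v(x)=\partial_tu(x,t)$ and
$j(x)=\fl{4v(x)/\delta}\ge0$. Both $u(\cdot,t)$ and $v$ have deterministic bounds
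that do not depend on $x$. By \eqref{qew}, $u(\cdot,t)$ is an $e$-path for
\[ e(x)=-F+\tfrac\delta4(1+j(x)), \]
and its gain on $[0,n+1]$ is at least $-2Ft$.

Let $\tau=c_0\delta^3\le1$. The number of nonnegative integer sequences
$j(1),\dots,j(n)$ with sum at most $\tau n$ is
\[
\binom{n+\fl{\tau n}}{n}\le\exp\bigl(\tau n\,(1+\log(2/\tau))\bigr)
\le\exp\bigl(\delta^2n/(16K^2)\bigr),
\]
provided $c_0$ is small enough in terms of $K$. Apply Lemma \ref{lm:unif} with
$y=\delta n/4$ to each such sequence for which $j(1)$ obeys the deterministic
bound. With probability tending to one, all the corresponding paths that are
bounded by $Ft$ have gain at most $-\delta n/4+K+2$. This is less than $-2Ft$ for
large $n$.

Therefore $\sum_{x=1}^nj(x)>\tau n$ with probability tending to one as
$n\to\infty$. By shift invariance, $\E v(0)\ge\delta\tau/4$. Integrate over $t$.
\end{proof}

\section{Barriers}\label{sec:bar}

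This section collects the facts about time-independent supersolutions at the
critical force. A {\sl barrier} on $[a,b]$ is a function $w$ such that
\[ \Delta w(x)+F_c\le f_x(w(x))\qquad\text{for }a<x<b. \]
The existence of a barrier whose values obey given constraints is an increasing
event. It depends only on the interior columns. By \eqref{tilt}, its probability is
unchanged if the constraints are translated in $x$ or shifted by an affine
function.

\subsection{Height of barriers}
Let $H(n)$ be the least $y\ge0$ such that, with probability at least $1/2$, there
is a barrier on $[0,n]$ with values in $[0,y]$. The minimum is attained by
compactness, and $H$ is nondecreasing. The first part of the next lemma is a form
of Larkin's bound $3/2$ on the roughness exponent \cite{Lar}.

\begin{lemma}\label{lm:H}
\begin{enumerate}[\ \ \rm(a)]
\item $H(n)\le Cn^{3/2}\sqrt{\log n}$ for $n\ge2$.
\item Let $\ell$ be affine and let $I$ be an interval of length at most $n$. The
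probability that no barrier on $I$ lies between $\ell$ and $\ell+y$ is at most
$2^{-\fl{y/(H(n)+1)}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $e\equiv-F_c$ and let $w$ be optimal for $G_n^e(0,0)$. Use \eqref{rate},
\eqref{Glaw} and Lemma \ref{lm:conc} for the whole path, and Lemma \ref{lm:unif}
with $R=Cn^3$ for each subinterval. With probability at least $1/2$, the total gain
of $w$ is at least $-C\sqrt{n\log n}$, and its gain over every subinterval is at
most $C\sqrt{n\log n}$.

The slope of $w$ at any point equals the gain of an initial segment. It also
equals the total gain minus the gain of a final segment. So all slopes are at most
$C\sqrt{n\log n}$ in absolute value. Thus $w$ is a barrier with
$|w|\le Cn^{3/2}\sqrt{\log n}$. Shift the range upward by \eqref{tilt}.

(b) The region contains $\fl{y/(H(n)+1)}$ parallel strips of height $H(n)$ at
vertical distance at least $1$ from each other. Each contains a barrier with
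probability at least $1/2$. These events are independent by (A1) and (A2).
\end{proof}

\subsection{Minima of barriers}
We use the following observation repeatedly. If $w\le w'$ at $x\pm1$ and
$w(x)=w'(x)$, then the barrier inequality for $w'$ at $x$ implies the one for $w$.

\begin{lemma}\label{lm:min}
\begin{enumerate}[\ \ \rm(a)]
\item There is a least nonnegative barrier $w$ on $[0,N]$. If $w'$ is a
nonnegative barrier on a subinterval and $w'\ge w$ at its endpoints, then
$w'\ge w$ on that subinterval.
\item Let $q:\Z\to\R$, let $I$ be an interval, and let $w_i$ be finitely many
barriers on intervals $I_i$. Assume that $w_i\ge q$ at both endpoints of $I_i$.
Assume also that each $x\in I$ is interior to some $I_i$ with $w_i(x)\le q(x)$.
Then $w(x)=\min\{w_i(x):x\in I_i\}$ is a barrier on $I$, and $w\le q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $F_cx(N-x)/2$ is a nonnegative barrier. The infimum $w$ of all
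nonnegative barriers is a barrier, by the observation and the continuity of $f_x$.
Replacing $w$ by $w\wedge w'$ on the subinterval gives another nonnegative barrier,
which must equal $w$.

(b) The two assumptions imply that at each $x\in I$ the minimum is attained by an
index $i$ with $x$ interior to $I_i$. Apply the observation.
\end{proof}

\subsection{Regular scales}
Suppose that $H(n)=0$ for all $n$. Then $\P\{f_0(0)\ge F_c\}=1$, and so $f\ge F_c$
everywhere almost surely. In that case $u\le(F-F_c)^+t$ and Theorem \ref{th:main}
holds. From now on we assume that $H$ is not identically zero.

Let $Q=M^{24}$, where $M\ge256$ is a power of $2$. It is an absolute constant,
chosen so large that \eqref{Q1} and \eqref{Q2} below hold. The {\sl scales} are the
numbers $Q,Q^2,Q^3,\dots$. For a scale $n$ put
\[ h(n)=\max\bigl\{H(m)(n/m)^{1/4}:\ m\le n\text{ is a scale}\bigr\}. \]
Then $h(n)\le Cn^{7/4}$ by Lemma \ref{lm:H}(a), and
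\be\label{hlow}
h(n')\ge(n'/n)^{1/4}h(n)\qquad\text{for scales }n'\ge n.
\ee
In particular $h(n)\ge cn^{1/4}$ whenever $h(n)>0$. Call a scale $n$
{\sl regular} if $h(n)>0$ and
\be\label{hup}
h(n')\le(n'/n)^{15/8}h(n)\qquad\text{for all scales }n'\ge n.
\ee

\begin{lemma}\label{lm:pliss}
There are infinitely many regular scales, and the $k$th is at most $C^k$.
\end{lemma}

\begin{proof}
For $j$ with $h(Q^j)>0$ put $z_j=\log_Qh(Q^j)-15j/8$. Then $z_{j+1}\ge z_j-2$ and
$z_j\le C-j/8$. Let $j_1$ maximize $z_j$, and let $j_{k+1}$ maximize $z_j$ over
$j>j_k$. Each $Q^{j_k}$ is regular. Moreover
$z_{j_{k+1}}\ge z_{j_k+1}\ge z_{j_k}-2$. Hence $C-j_k/8\ge z_{j_1}-2k$, which gives
$j_k\le Ck$.
\end{proof}

\section{Traps}\label{sec:trap}

This section proves the central estimate of the paper.

\begin{proposition}\label{pr:trap}
There are constants $p,\e\in(0,1)$ and $D<\infty$ with this property. For every
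regular scale $n$ there is an integer $N\in[n,Dn]$ such that, with probability at
least $p$, some barrier $w$ on $[-N,N]$ satisfies
\[
w\ge0,\qquad w(x)\le h(n)/4\ \text{ for }|x|\le\e n,\qquad w(\pm N)\ge2h(n).
\]
\end{proposition}

We first treat scales at which $h$ and $H$ agree, and then extend these traps to
larger scales.

\subsection{Traps at record scales}

\begin{lemma}\label{lm:joint}
Let $m$ be a scale such that $Y:=H(m)=h(m)>0$ and $H(Qm)\le Q^{15/8}Y$. There is an
integer $r\ge0$ with $r+1\ge cm$ such that the following event has probability at
least $c$. On some interval $[a,b]$ with $-Qm\le a<-r$ and $r<b\le Qm$ there is a
barrier $w$ with
\be\label{joint}
w\ge0,\qquad w\le Y/64\ \text{ on }[-r,r],\qquad w(a)\wedge w(b)\ge Y/8.
\ee
\end{lemma}

\begin{proof}
Put $N=Qm$, $Q_*=Q^{15/8}$, $\eta=1/256$ and $J=[m,N-m]$. Let $w$ be the least
nonnegative barrier on $[0,N]$. The event $E=\{w\le Q_*Y\}$ has probability at
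least $1/2$.

\smallskip
{\bf Step 1.} We show that on $E$, outside an event of probability $1/8$, there is
an interval $[a,b]\subset J$ on which $w$ dips at least $Y/8$ below its chord.

Suppose that $E$ occurs and there is no such interval. Let $\hat w$ be the least
concave majorant of $w$ on $J$. Then $\hat w-Y/8\le w\le\hat w$ and
$0\le\hat w\le Q_*Y$. On $[N/4,3N/4]$ the slopes of $\hat w$ are at most $8Q_*Y/N$
in absolute value.

Cut $[N/4,3N/4]$ into $Q/(2M)$ intervals of length $Mm$. On one of them, say $I$,
the slope of $\hat w$ decreases by at most $32MQ^{-1/8}Y/m$. On $I$ the function
$\hat w$ therefore exceeds its chord by at most
\[ 32M^2Q^{-1/8}Y=32Y/M\le Y/8. \]
So $w$ is within $Y/8$ of this chord. After rounding, we find an affine $\ell$
whose values at the endpoints of $I$ lie in $(Y/8)\Z\cap[-Y/4,Q_*Y]$, such that
$\ell\le w\le\ell+3Y/8$ on $I$.

There are at most $121Q^5$ possible pairs $(I,\ell)$. Fix one and cut $I$ into $M$
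intervals of length $m$. Since $3Y/8<H(m)$, each of these carries a barrier between
$\ell$ and $\ell+3Y/8$ with probability less than $1/2$. The $M$ events involve
disjoint sets of columns. So the probability to be bounded is at most
\be\label{Q1}
121Q^5\,2^{-M}\le1/8.
\ee

{\bf Step 2.} Assume that $m\ge Q^2$ and $Y\ge Q^{1/4}$. This excludes only
finitely many $m$, because $Y\ge cm^{1/4}$. Put $L_0=2QQ_*$. We show that on $E$,
outside an event of probability $1/8$,
\be\label{cont}
|w(y)-w(x)|\le L_0Y|y-x|/m+2\eta Y\qquad\text{for all }x,y\in J.
\ee

Let $\mu=m/(2Q)$. Consider the pairs $(I',\ell')$ in which
$I'=[i\mu,(i+2)\mu]\subset[0,N]$ with $i\in\Z$, and $\ell'$ is affine with values
in $\eta Y\Z\cap[-Q_*Y,3Q_*Y]$ at the endpoints of $I'$. There are at most
$C_0Q^6$ such pairs, where $C_0$ is an absolute constant. By \eqref{hlow},
$H(2\mu)+1\le2Q^{-1/4}Y$. By Lemma \ref{lm:H}(b), every $I'$ carries a barrier
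between $\ell'$ and $\ell'+\eta Y$ for every $\ell'$, except with probability at
most
\be\label{Q2}
C_0Q^6\,2^{-\fl{\eta Q^{1/4}/2}}\le1/8.
\ee

Suppose that this happens and that $E$ occurs. Let $x\in J$, and let $\ell$ be the
chord of $w$ over $[x,x+\mu]$. This interval lies in some $I'$, and
$\ell\le\ell'\le\ell+\eta Y$ on $I'$ for one of the listed $\ell'$. Lemma
\ref{lm:min}(a) gives $w\le\ell+2\eta Y$ on $[x,x+\mu]$. The same argument works on
$[x-\mu,x]$. Both chords have slopes bounded by $Q_*Y/\mu=L_0Y/m$, so \eqref{cont}
holds for $|y-x|\le\mu$. For $|y-x|>\mu$ it follows from $0\le w\le Q_*Y$.

\smallskip
{\bf Step 3.} Keep the assumption of Step 2, and assume also that
$r:=\fl{\eta m/(6L_0)}\ge1$. With probability at least $1/4$, the event $E$ occurs
and the conclusions of both steps hold. Work on this event.

Lower the chord of $w$ over $[a,b]$ until it is below $w$ on $[a,b]$ and touches
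it, say at $x$. Call the resulting affine function $\ell$, and put $z=w-\ell$. Then
\[ z\ge0\text{ on }[a,b],\qquad z(x)=0,\qquad z(a)=z(b)\ge Y/8. \]
Since $w(x)\le w(a)\vee w(b)-Y/8$, inequality \eqref{cont} gives
$L_0Y(b-a)/m\ge2\eta Y$. A second use of \eqref{cont} then bounds the slope of
$\ell$ by $2L_0Y/m$ in absolute value. Hence
\[ z(y)\le3L_0Y|y-x|/m+2\eta Y\qquad\text{for }y\in J. \]
Choose $x'\in r\Z$ with $|x-x'|\le r$. Then $z\le3\eta Y$ on $J\cap[x'-r,x'+r]$.
In particular $[x'-r,x'+r]$ contains $x$ but neither $a$ nor $b$, so it lies in the
interior of $[a,b]$.

Finally choose an affine $\ell''$ with values in $\eta Y\Z$ at $0$ and $N$ such
that $\ell-\eta Y\le\ell''\le\ell$ on $[0,N]$. Then $w-\ell''$ satisfies
\eqref{joint} with $[x'-r,x'+r]$ in place of $[-r,r]$. The number of possible pairs
$(x',\ell'')$ is bounded independently of $m$. For each fixed pair, the probability
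that such a barrier exists is at most the probability of the event in the lemma, by
\eqref{tilt}. This proves the lemma for all large $m$.

For the finitely many remaining $m$, use only Step 1 and take $r=0$ and $x'=x$.
The slope of $\ell$ is at most $Q_*Y$ in absolute value, so there are again
finitely many pairs $(x',\ell'')$.
\end{proof}

\subsection{Traps at regular scales}
The scale $m$ that attains the maximum in $h(n)$ can be much smaller than $n$. In
that case barriers are unusually flat on all scales between $m$ and $n$. We attach
long arms made of such barriers to a convex core made of traps of scale $m$.

\begin{proof}[Proof of Proposition \ref{pr:trap}]
Let $m\le n$ attain the maximum in the definition of $h(n)$, and put $Y=H(m)$. By
\eqref{hlow}, $h(n')=Y(n'/m)^{1/4}$ for all scales $n'$ between $m$ and $n$. This
and \eqref{hup} show that $m$ satisfies the hypotheses of Lemma \ref{lm:joint}.
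Since $Y\ge c$, they also give
\be\label{Hrange}
H(s)+1\le CY(s/m)^{1/4}\qquad\text{for integers }s\in[m,Qn].
\ee

{\bf Step 1. The profile.} For real $s\ge m$ define
\[ \rho(s)=\min\bigl\{Y(s/m)^{1/2},\ h(n)(s/n)^{1/8}\bigr\}. \]
This function is increasing and concave. It satisfies $\rho(m)=Y$, $\rho(n)=h(n)$,
$\rho(2s)\le\sqrt2\rho(s)$ and $\rho'\le Y/(2m)$. In the sense of distributions,
$-\rho''\ge\frac7{64}\rho(s)/s^2$.

Let $B\ge4$ be an integer constant, to be fixed in Step 2. Put
\[ \kappa=\frac{Y}{8Q^2m^2},\qquad x_0=4BQ^2m,\qquad N=x_0-m+2n. \]
For $|x|\ge x_0$ write $s(x)=|x|-x_0+m$, so that $s(\pm N)=2n$. Define
\[
q(x)=\begin{cases}\kappa x^2/2,&|x|\le x_0,\\
\kappa x_0^2/2+B\bigl(\rho(s(x))-Y\bigr),&|x|\ge x_0.\end{cases}
\]
We have $\kappa x_0=BY/(2m)$ and $\kappa x_0^2/2=B^2Q^2Y$. Hence $q$ is Lipschitz
with constant $BY/(2m)$, and $q(x)-\kappa x^2/2$ is concave on $\R$. Also
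$q(x)\ge B\rho(s(x))$ for $|x|\ge x_0$. We will apply Lemma \ref{lm:min}(b) with
this $q$ and $I=[-N,N]$.

\smallskip
{\bf Step 2. The arms.} Write $n=2^km$, and let $s_j=2^jm$ for $1\le j\le k+1$. On
each of the half-lines $\pm x\ge x_0$, let $I_j$ be the interval where
$s_j/2\le s(x)\le4s_j$. Its {\sl middle} is the part where $s_j\le s(x)\le2s_j$.
The middles cover all $x\in I$ with $|x|\ge x_0+m$.

Let $\ell_j$ be the chord of $q$ over the middle of $I_j$. By concavity,
$\ell_j\le q$ on the middle. By the bound on $\rho''$, there is an absolute
constant $c_1>0$ such that $\ell_j-c_1B\rho(s_j)\ge q$ at both endpoints of $I_j$.
We ask for a barrier $w_j$ on $I_j$ with
\[ \ell_j-c_1B\rho(s_j)\le w_j\le\ell_j. \]
Such a barrier is at most $q$ on the middle and at least $q$ at the endpoints.
Since $\ell_j$ increases with $|x|$, it also satisfies
\be\label{armlow}
w_j\ge B\rho(s_j/2)\qquad\text{on }I_j.
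\ee

By \eqref{Hrange},
\[
\frac{\rho(s_j)}{H(4s_j)+1}\ge c\min\bigl\{2^{j/4},\,2^{(k-j)/8}\bigr\}.
\]
So by Lemma \ref{lm:H}(b) we can fix $B$, independently of $m$ and $n$, such that
all the barriers $w_j$ on both sides exist with probability at least $1/2$.

\smallskip
{\bf Step 3. The core.} Take $r$ from Lemma \ref{lm:joint} and put
$r'=r\wedge\fl{m/(32B)}$. Consider the points $z\in(2r'+1)\Z$ with
$|z|\le x_0+2m$. Their number is at most $C$. The intervals $[z-r',z+r']$ cover all
$x$ with $|x|\le x_0+m$. For each such $z$ put
\[ \ell_z(x)=q(z)+q'(z)(x-z)-Y/16, \]
where $q'$ is the right derivative. Since $q-\kappa x^2/2$ is concave and
$\kappa(Qm)^2/2=Y/16$,
\[ q(x)\le\ell_z(x)+Y/8\qquad\text{for }|x-z|\le Qm. \]
The Lipschitz bound on $q$ gives
\[ q(x)\ge\ell_z(x)+Y/16-Y/32\ge\ell_z(x)+Y/64\qquad\text{for }|x-z|\le r'. \]

We ask for a barrier $w_z$ such that $w_z-\ell_z$ is as in Lemma \ref{lm:joint},
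centered at $z$. This has probability at least $c$. Such a barrier is at most $q$
on $[z-r',z+r']$ and at least $q$ at its endpoints. On its whole domain,
\be\label{corelow}
w_z\ge q-Y/8.
\ee

{\bf Step 4. Gluing.} All the events of Steps 2 and 3 are increasing. By (A3) they
occur together with probability at least a constant $p>0$. On their intersection,
Lemma \ref{lm:min}(b) gives a barrier $w\le q$ on $[-N,N]$. By \eqref{armlow} and
\eqref{corelow}, $w\ge-Y/8\ge-h(n)/8$.

An arm that contains $N$ or $-N$ has $s_j/2\ge m\vee(n/4)$. By \eqref{armlow} it is
at least $Bh(n)/2$ there. A piece of the core that contains $N$ or $-N$ is at least
$Bh(n)-Y/8$ there. Hence $w(\pm N)\ge2h(n)$.

Finally, $q(x)\le Ch(n)(|x|/n)^{1/8}$ for $|x|\le n$. For $|x|\le m$ this follows
from the Lipschitz bound, and for $|x|\ge m$ it follows from
$q(x)\le(B^2Q^2+B)\rho(|x|)$. Choose the constant $\e$ so that $q(x)\le h(n)/8$ for
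$|x|\le\e n$. Shifting all constraints upward by $h(n)/8$ does not change the
probability, and gives the proposition with $D=4BQ^2+2$.
\end{proof}

\section{Renormalization of the speed}\label{sec:speed}

This section proves Theorem \ref{th:main}. Let $p$, $\e$ and $D$ be as in
Proposition \ref{pr:trap}. For a regular scale $n$ put
\[ \kappa(n)=\frac{h(n)}{4D^2n^2}. \]
Traps survive the excess force $\kappa(n)$. Indeed, the function
$\psi(x)=\kappa(n)(N^2-x^2)/2$ takes values in $[0,h(n)/8]$ on $[-N,N]$ and has
$\Delta\psi=-\kappa(n)$. Apply Proposition \ref{pr:trap} to the medium $f^\psi$ and
add $\psi$ to the barrier. With probability at least $p$, we obtain a function $w$
on $[-N,N]$ such that
\be\label{trap2}
\begin{gathered}
\Delta w(x)+F_c+\kappa(n)\le f_x(w(x))\quad\text{for }|x|<N,\\
w\ge0,\qquad w(x)\le\tfrac38h(n)\ \text{ for }|x|\le\e n,\qquad w(\pm N)\ge2h(n).
\end{gathered}
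\ee
This event depends only on the medium at nonnegative heights.

Let $\Lambda\ge1$ be a constant, chosen in the proof below. For a regular scale $n$
and $s>0$, say that the pair $(n,s)$ is {\sl controlled} if the solution of
\eqref{qew} with force $F_c+\kappa(n)$ satisfies
\be\label{ctrl}
\E\exp\Bigl(\frac{\Lambda}{h(n)}\Bigl[\max_{|x|\le\e n}u(x,t)-st\Bigr]\Bigr)
\le e^{3\Lambda}\qquad\text{for all }t\ge0.
\ee

\begin{proposition}\label{pr:step}
There are constants $\Lambda\ge1$, $\theta\in(0,1)$ and $R<\infty$ with this
property. If $(n_0,s)$ is controlled, $n_0\ge R$, and $n\ge Rn_0$ is regular, then
$(n,\theta s)$ is controlled.
\end{proposition}

\begin{proof}
We will choose first $\Lambda$, then a small $\xi\in(0,\frac1{10}]$, and then $R$.
The constants $C$ in this proof do not depend on these three or on $s$. Put
\[
A=h(n),\quad r=\e n,\quad \lambda=\Lambda/A,\quad T=A/s,\quad S=n/n_0,\quad
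g(y)=Ay^2/r^2.
\]
Let $u$ be the solution with force $F=F_c+\kappa(n)$. By \eqref{hlow} and
\eqref{hup} we have $A\ge S^{1/4}h(n_0)$ and $A/n^2\le S^{-1/8}h(n_0)/n_0^2$. So for
large $R$,
\be\label{large}
\frac{2A}{r^2}+\kappa(n)\le\kappa(n_0),\qquad \xi A\ge2,\qquad r\ge20,\qquad
\lambda\le\frac{\Lambda}{2h(n_0)}.
\ee
Cut $\Z$ into blocks $I_i=[id,(i+1)d)$ of length $d=\fl{r/10}$. Then
\be\label{gi}
g_i:=\min_{I_i}g\ge A\bigl((|i|-1)^+\bigr)^2/400.
\ee

For $j\ge0$ and $z\in\Z$ define
\[
\bar u_j(y)=\ce{u(y,jT)}+1,\qquad
W_j(z)=\sup_{y\in\Z}\{\bar u_j(y)-g(y-z)\},\qquad Z_j=\E e^{\lambda W_j(0)}.
\]
Each $W_j$ is bounded, and the law of $W_j(z)$ does not depend on $z$. Our goal is
the inequality
\be\label{goal}
Z_{j+1}\le e^{\Lambda-p/4}Z_j.
\ee
Fix $j$ and condition on $\bar u_j$. Write $W=W_j$.

\smallskip
{\bf Step 1. Free evolution.} Let $\varphi(y)=\inf_{z\in\Z}\{W(z)+g(y-z)\}$. This
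is a bounded function, determined by $\bar u_j$, with $\varphi\ge\bar u_j$. As an
infimum of translates of $g$, it satisfies $\Delta\varphi\le2A/r^2$. Moreover,
\be\label{phi}
\varphi(y)\le W(0)+g(y)\ \text{ for all }y,\qquad
\varphi(y)\le W(id)+A/100\ \text{ for }y\in I_i.
\ee
Let $V$ solve \eqref{qew} with force $F_c+\kappa(n_0)$ in the medium $f^\varphi$.
By \eqref{large}, $\varphi+V$ is a supersolution for the force $F$ in the medium
$f$. Lemma \ref{lm:comp} gives
\be\label{free}
u(y,jT+t)\le\varphi(y)+V(y,t)\qquad\text{for }t\ge0.
\ee

Since $V\ge0$, Lemma \ref{lm:renew} shows that the conditional law of $V$ is that
of the solution with force $F_c+\kappa(n_0)$ in the original medium. Put
\[ X_i=\max_{y\in I_i}V(y,T)-(1+\xi)A. \]
Each block is covered by at most $S$ translates of $[-\e n_0,\e n_0]$. Since
$sT=A$, inequality \eqref{ctrl} for $(n_0,s)$ gives
\[
\P\{X_i>y\mid\bar u_j\}\le S\exp\Bigl(3\Lambda-\frac{\Lambda(\xi A+y)}{h(n_0)}\Bigr)
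\qquad\text{for }y\ge0.
\]
By the last inequality of \eqref{large},
\be\label{chi}
\E\bigl[e^{\lambda X_i}\one\{X_i>0\}\bigm|\bar u_j\bigr]
\le\chi:=\sup_{S'\ge R}2S'\exp\bigl(3\Lambda-\Lambda\xi(S')^{1/4}\bigr).
\ee
For fixed $\Lambda$ and $\xi$, we have $\chi\to0$ as $R\to\infty$.

\smallskip
{\bf Step 2. The trap.} Let $\cJ$ be the set of $i$ such that $I_i$ meets
$[-N,N]$. It has at most $C$ elements. Put
\[ \ell=\max_{i\in\cJ}W(id)+A/100, \]
so that $\ell\ge\varphi$ on $[-N,N]$. Let $\cG$ be the event that $X_i\le0$ for all
$i\in\cJ$ and that some $w$ satisfies \eqref{trap2} in the medium
$(f_x(\ell+\cdot))_x$. By Lemma \ref{lm:renew} and \eqref{chi},
\be\label{Gc}
\P(\cG^c\mid\bar u_j)\le1-p+C\chi.
\ee

On $\cG$ we have $u(\cdot,jT)\le\ell\le\ell+w$ on $[-N,N]$. By \eqref{free}, during
$[jT,(j+1)T]$ we also have $u(\pm N,\cdot)\le\ell+2A\le\ell+w(\pm N)$. Lemma
\ref{lm:comp} keeps $u$ below $\ell+w$ on $[-N,N]$ up to time $(j+1)T$. Since
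$\bar u_{j+1}\le u(\cdot,(j+1)T)+2$ and $A\ge20$, it follows that on $\cG$,
\be\label{held}
\bar u_{j+1}(y)\le\max_{i\in\cJ}W(id)+A/2\qquad\text{for }|y|\le r.
\ee

{\bf Step 3. The recursion.} For $y\in I_i$, inequalities \eqref{phi} and
\eqref{free} give three bounds:
\[
\bar u_{j+1}(y)-g(y)\le
\begin{cases}
W(id)+2A+X_i-g_i&\text{if }X_i>0,\\
W(0)+(1+2\xi)A&\text{if }X_i\le0,\\
W(id)+\frac32A-(A\vee g_i)&\text{if }X_i\le0\text{ and }|y|>r.
\end{cases}
\]
On $\cG^c$ use the first two. On $\cG$ use the first, the third and \eqref{held}.
Taking the supremum over $y$ yields
\begin{align*}
e^{\lambda W_{j+1}(0)}&\le\one_{\cG^c}\,e^{\lambda W(0)+(1+2\xi)\Lambda}
+\sum_{i\in\cJ}e^{\lambda W(id)+\Lambda/2}\\
&\quad+\sum_{i\in\Z}e^{\lambda W(id)}
\Bigl(\one\{X_i>0\}\,e^{2\Lambda+\lambda X_i-\lambda g_i}
+e^{3\Lambda/2-\lambda(A\vee g_i)}\Bigr).
\end{align*}
By \eqref{gi} and $\Lambda\ge1$, we have $\sum_ie^{-\lambda g_i}\le C$ and
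$\sum_ie^{-\lambda(A\vee g_i)}\le Ce^{-\Lambda}$. Take conditional expectations
with \eqref{chi} and \eqref{Gc}, and then take expectations. The result is
\[
Z_{j+1}\le e^{\Lambda}Z_j
\Bigl[(1-p+C\chi)e^{2\xi\Lambda}+C\chi e^{\Lambda}+Ce^{-\Lambda/2}\Bigr].
\]
Choose $\Lambda$ so that $Ce^{-\Lambda/2}\le p/4$. Then choose $\xi$ so that
$(1-p)e^{2\xi\Lambda}\le1-3p/4$. Finally choose $R$ so that \eqref{large} holds and
the terms with $\chi$ add up to at most $p/4$. The bracket is then at most $1-p/4$,
which proves \eqref{goal}.

\smallskip
Put $\theta=1-p/(4\Lambda)$. Since $Z_0=e^\lambda\le e^\Lambda$, we have
$Z_j\le e^{\Lambda+\theta\Lambda j}$. Given $t\ge0$, let $j=\ce{t/T}$. Then
$\max_{|x|\le r}u(x,t)\le W_j(0)+A$ and
$\theta\Lambda j\le\lambda\theta st+\Lambda$. This gives \eqref{ctrl} for
$(n,\theta s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose a regular scale $n_1\ge R$ with $\kappa(n_1)\le1$. The pair $(n_1,K+1)$ is
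controlled, because $u\le Ft\le(K+1)t$. Let $n_{k+1}$ be the least regular scale
that is at least $Rn_k$. By Proposition \ref{pr:step}, $(n_k,s_k)$ is controlled
for $s_k=(K+1)\theta^{k-1}$.

The scale $n_{k+1}$ comes at most $\ce{\log_QR}$ places after $n_k$ in the list of
regular scales. So $n_k\le C^k$ by Lemma \ref{lm:pliss}. Hence there is a constant
$C_1>1/\theta$ such that
\[ h(n_k)\le C_1^k\quad\text{and}\quad\kappa(n_k)\ge C_1^{-k}
\qquad\text{for all }k\ge1. \]
Define $\beta\in(0,1)$ by $\theta=C_1^{-\beta}$.

Let $0\le\delta\le1$ and $t\ge1$. Let $k\ge0$ be the largest integer with
$C_1^k\le\delta^{-1}\wedge\sqrt t$. Then
\[ \theta^{k+1}\le\delta^\beta+t^{-\beta/2}. \]
If $k=0$, the theorem follows from $u\le(K+1)t$. If $k\ge1$, then
$\delta\le\kappa(n_k)$ and $h(n_k)\le\sqrt t$. By monotonicity in $F$, inequality
\eqref{ctrl} and Markov's inequality,
\[ \P\{u(0,t)>s_kt+y\sqrt t\,\}\le e^{3\Lambda-y}. \]
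Since $s_k\le C(\delta^\beta+t^{-\beta/2})$, the proof is complete.
\end{proof}

\appendix
\section{Comparison and renewal}\label{app}

A {\sl subsolution} satisfies the differential equation in \eqref{qew} with $\le$
in place of equality, and a {\sl supersolution} satisfies it with $\ge$. On a
finite interval this is required only at interior sites. A time-independent $w$
with $\Delta w+F\le f_x(w)$ is a supersolution.

\begin{lemma}\label{lm:comp}
Let $I$ be $\Z$ or a finite interval. Let $u$ be a bounded subsolution and $u'$ a
bounded supersolution on $I\times[t_0,t_1]$. Suppose that $u\le u'$ at time $t_0$,
and at all times at the endpoints of $I$ if it has any. Then $u\le u'$ on
$I\times[t_0,t_1]$.
\end{lemma}

\begin{proof}
Let $z(t)=\sup_x(u-u')^+(x,t)$. At an interior site where $u>u'$,
\[ \partial_t(u-u')\le\bigl[\Delta(u-u')+L(u-u')\bigr]^+\le(2+L)z(t). \]
Hence $z(t)\le(2+L)\int_{t_0}^tz(s)\,ds$, and $z=0$ by Gronwall's inequality.
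\end{proof}

The last lemma says that the medium ahead of the line is fresh.

\begin{lemma}\label{lm:renew}
Let $u$ solve \eqref{qew}, fix $t$, and put $\bar u=\ce{u(\cdot,t)}+1$. Let
$I\subset\Z$, and let $\varphi:I\to\R$ be a measurable function of $\bar u$ with
$\varphi\ge\bar u$ on $I$. Conditionally on $\bar u$, the family
$(f_x(\varphi(x)+y))_{x\in I,\,y\ge0}$ has the law of $(f_x(y))_{x\in I,\,y\ge0}$.
\end{lemma}

\begin{proof}
It is enough to treat finite $I$. Fix $a\in\Z^I$. Define a medium $f'$ by
$f'_x(y)=f_x(y\wedge a_x)$ for $x\in I$ and $f'_x=f_x$ for $x\notin I$. Let $u'$ be
the solution in this medium.

Solutions are nondecreasing in time. So if either $u$ or $u'$ is at most $a$ on $I$
at time $t$, then it solves both equations on $[0,t]$, and the two solutions agree
there. Consequently the event $\{\bar u=a+1\text{ on }I\}$ is determined by $f'$,
and on this event so is the whole of $\bar u$.

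By (A1) and (A2), the family $(f_x(a_x+1+y))_{x\in I,\,y\ge0}$ is independent of
$f'$ and has the required law. Sum over $a$ to obtain the claim for
$\varphi=\bar u$. A further upward shift of each column, by an amount determined by
$\bar u$, preserves the conditional law by (A1).
\end{proof}

\end{document}
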